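\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\renewcommand{\P}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\coRP}{\mathsf{coRP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{One-Sided Error Hierarchies and $\BPP\not\subseteq\NP^{\RP}$\\ for Total Functions in Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two-sided error cannot be reduced to one-sided error by any constant nesting of oracles, even for total functions. Some total function with $O(\log^2N)$ randomized communication complexity lies outside all of the communication classes $\NP^{\RP},\NP^{\RP^{\RP}},\ldots$, with a polynomial lower bound in each case. Watson (2026) asked for the first of these separations, which was open even for partial functions. We also prove that the hierarchy $\RP\subseteq\RP^{\RP}\subseteq\cdots$ is infinite for total functions. Both results come from a new way to remove a promise: the input carries a zero-knowledge proof of the promise, and a lifting lemma shows that efficient protocols learn essentially nothing from that proof.
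\end{abstract}


\section{Introduction} \label{sec:intro}

A randomized protocol has \emph{one-sided error} if it never accepts a $0$-input. In two-party communication complexity, $\RP$ and $\BPP$ are the classes of functions on $N$-bit inputs that have $\polylog N$ cost protocols with one-sided and two-sided error, respectively. The two classes differ for a shallow reason: \textsc{Equality} has one-sided error, but on the wrong side. The more interesting question, discussed for instance in \cite[\S5.2]{HH24}, is whether every two-sided-error protocol can be replaced by one assembled from one-sided-error parts.

Oracles formalize the assembly. Define $\RP_0=\P$ and $\RP_k=\RP^{\RP_{k-1}}$. Then
\[\RP~\subseteq~\P^{\RP}~\subseteq~\RP_2~\subseteq~\RP_3~\subseteq~\cdots~\subseteq~\BPP,\]
and allowing nondeterminism at the top gives the larger classes $\NP^{\RP_{k-1}}\supseteq\RP_k$.

Previous separations concern the bottom of this hierarchy. For partial functions, $\BPP\not\subseteq\P^{\RP}$ follows from $\BPP\not\subseteq\P^{\NP}$ \cite{PSS14}, and it is known that $\BPP\not\subseteq\NP^{\textsc{Equality}}$ \cite{PSS23}. Whether $\P^{\RP}=\BPP$ for total functions was asked in \cite{PSW21}, which proved that the boolean hierarchy over $\RP$ is strict. Wang and Wu \cite{WW26} recently gave a negative answer. Watson \cite{Wat26}, after separating $\NP^{\BPP}$ from $\MA$, singled out $\BPP\not\subseteq\NP^{\RP}$ as an open problem. He pointed out that its consequences $\BPP\not\subseteq\RP^{\RP}$ and $\NP^{\BPP}\not\subseteq\NP^{\RP}$ were open too, the former even in query complexity, although a relativized separation of the time complexity classes was known \cite{MV96,BF99}.

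We solve this problem for all levels of the hierarchy at once, with a total function.

\begin{theorem} \label{thm:bpp}
There is a total function with randomized communication complexity $O(\log^2N)$ that is not in $\NP^{\RP_k}$ for any constant $k$. For each $k\ge1$, it requires cost $N^{\Omega(1/k)}$ in that model.
\end{theorem}

The proof uses only two properties of the oracles: each is in $\BPP$, and each is in $\NP$ relative to the next. The first property cannot be dropped, since $\BPP\subseteq\NP^{\NP}$ \cite{Lau83}. The same technique separates the levels from each other.

\begin{theorem} \label{thm:strict}
For every constant $k\ge1$, there is a total function in $\coRP_k$ that is not in $\NP^{\RP_{k-1}}$. It requires cost $N^{\Omega(1/k^2)}$ in the latter model.
\end{theorem}

The upper bound in Theorem~\ref{thm:strict} uses only total oracles, while both lower bounds allow partial oracles. So under either convention, the following holds for total functions:
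\[\RP\subsetneq\RP_2\subsetneq\RP_3\subsetneq\cdots\subsetneq\BPP\qquad\qquad\NP\subsetneq\NP^{\RP}\subsetneq\NP^{\RP_2}\subsetneq\cdots\subsetneq\NP^{\BPP}\]

The main obstacle is totality. The closest earlier technique is that of Gavinsky \cite{Gav26}, also used in \cite{WW26}. It combines cheat sheets \cite{ABK16,ABB16} with fully linear PCPs \cite{BBC19}: the answers to some promise problems form an address, and at that address the input holds a proof that the promises are satisfied. That proof discloses the answers. A protocol can therefore guess the address by sampling and then confirm its guess with one-sided error, which puts the function of \cite{WW26} in $\RP_2$. We need a proof that certifies the promise and is useless for certifying the answer, even to a protocol that knows where the proof is. Our construction provides one for every promise that has polynomial-size circuits.


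\subsection{Definitions} \label{sec:def}

We follow the conventions of \cite{Wat26}. A two-party function takes values in $\{0,1,\bot\}$. An input is \emph{valid} if its value is not $\bot$, and the function is \emph{total} if all inputs are valid. Randomized protocols use public coins and have error at most $1/3$ on valid inputs. Logarithms are base $2$, and $(1\pm\varepsilon)a$ denotes a number within $\varepsilon a$ of $a$.

A \emph{$G$-oracle protocol} is a deterministic protocol that may also, at unit cost, learn $G(x',y')$, where Alice picks $x'$ and Bob picks $y'$, each of length $\poly N$. On valid inputs, all queries must be valid inputs of $G$. An $\NP^G$-type protocol of cost $d$ for $F$ is a set of at most $2^d$ such protocols of cost $d$, such that some member accepts each $1$-input and no member accepts a $0$-input. An $\RP^G$-type protocol of cost $d$ is a distribution over such protocols that accepts each $1$-input with probability at least $2/3$ and never accepts a $0$-input. The classes $\NP^{\mathcal C}$ and $\RP^{\mathcal C}$ allow cost $\polylog N$ and any $G\in\mathcal C$. Sampling $O(N)$ protocols shows $\RP^{\mathcal C}\subseteq\NP^{\mathcal C}$, and error reduction shows $\RP_k\subseteq\BPP$.

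We prove our lower bounds against a normal form. A \emph{$1$-level protocol} of cost $d\ge2$ for $F$ is a set of at most $2^d$ rectangles whose union contains every $1$-input and no $0$-input. For $k\ge2$, a \emph{$k$-level protocol} of cost $d$ is a set of at most $2^d$ \emph{checklists}. A checklist is a sequence $(G_1,\ldots,G_d)$ of partial functions on the same inputs as $F$, each having both a $(k-1)$-level protocol of cost $d$ and a randomized protocol of cost $d$. An input \emph{passes} the checklist if all $d$ values are $0$. On every valid input of $F$, we require:
\begin{itemize}
\item In each checklist, the first value other than $0$, if there is one, is $1$.
\item $F=1$ iff the input passes some checklist.
\end{itemize}
Shorter checklists can be padded with the constant $0$ function.

\begin{lemma} \label{lem:normal}
Let $k\ge1$ be a constant and $G\in\RP_{k-1}$. If $F$ has an $\NP^G$-type protocol of cost $d\ge1$, then $F$ has a $k$-level protocol of cost $d\cdot\polylog N$.
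\end{lemma}

\begin{proof}
A rectangle can be viewed as a checklist whose only entry is the indicator of its complement. By induction, every $j$-level protocol thus gives a $(j+1)$-level protocol of the same cost.

For $k=1$, answer the queries by deterministic protocols and take the accepting rectangles. For $k\ge2$, the oracle $G$ has a randomized protocol and, by induction, a $(k-1)$-level protocol, both of cost $\polylog N$. Fix a member of the $\NP^G$-type protocol and an accepting transcript, including oracle answers. Each query is now a partial function of $(x,y)$, and it inherits both protocols from $G$. Start a checklist with the rectangle of inputs consistent with the transcript's messages. Then go through the queries in order. If the recorded answer is $0$, append the query itself. If it is $1$, append one of the query's checklists (or rectangles, if $k=2$). Take all checklists obtainable in this way.

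Suppose a valid input passes all entries before those for some query. Then the earlier recorded answers are correct, so this query is really made, and so it is valid. Hence the first value other than $0$ among its entries cannot be $\bot$, and if all its entries are $0$ then its recorded answer is correct too. This gives the first requirement, and shows that only $1$-inputs pass. Conversely, an accepting run yields a checklist that the input passes.
\end{proof}


\section{Approach} \label{sec:approach}


\subsection{Intuition} \label{sec:intuition}

\paragraph{Intuition for the lower bound:} Consider decision trees for the partial function that distinguishes weight $2n/3$ from weight $n/3$. Let $\beta$ and $\alpha$ be uniform over its $1$-inputs and $0$-inputs. We argue by induction on $k$ that a $k$-level function that is $1$ with noticeable probability under one of these distributions is nonzero with noticeable probability under the other, even after a few bits have been fixed. For $k=1$ this holds because a short certificate is compatible with both weights.

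For larger $k$, some checklist is passed with noticeable probability under $\beta$. A randomized tree can test the checklist, so by amplifying the test and fixing the bits read along a suitable path, we can make the probability of passing overwhelming. (Such boosting steps appear in \cite{Kla03,Gav25,GHR26,Wat26}.) Now switch to $\alpha$, keeping these bits fixed. If some entry of the checklist were $1$ with noticeable probability under $\alpha$, then the induction hypothesis, with the two distributions exchanged, would make it nonzero too often under $\beta$. So the checklist is passed under $\alpha$ as well. The alternation resembles the back-and-forth relations of model theory \cite{AK00}. For Theorem~\ref{thm:strict} we use two distributions that survive just $k$ exchanges.

\paragraph{Intuition for totality:} We let the input encode a polynomial $C$ that holds the string $z$ together with a proof that $z$ satisfies the promise. Correctness of the proof is a polynomial identity, so it can be tested on every input. If $C$ were the sum of a share of Alice's and a share of Bob's, then the parties could compute any linear function of the proof, and it would be hard to keep anything from them. Instead we take $C=\sum_ix_iy_i$, where the $x_i$ and $y_i$ are polynomials. This is the polynomial that Merlin sends in the protocol of \cite{AW09}. Evaluating it at a point is cheap. We show that a large rectangle can do little more than that: it splits into pieces that each reveal only the residue of $C$ modulo some low-degree polynomial.

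This gives us a place to hide things. We store $z$ at points of the base field, where it is easy to read, and we store the rest of the proof at points of high degree over the base field. After randomizing the unused degrees of freedom, a low-degree residue of $C$ depends on only a few bits of $z$. Checking a circuit by a divisibility condition, as in \cite{GGPR13}, and obtaining zero-knowledge PCPs \cite{KPT97} by randomizing a low-degree extension, as in \cite{BCGV16}, are standard ideas. What we add is a version whose secrecy survives arbitrary low-cost communication.


\subsection{The total function} \label{sec:function}

Let $f\colon\{0,1\}^n\to\{0,1,\bot\}$ have a set of valid inputs recognized by a circuit of size $\poly n$. Throughout, $n$ is sufficiently large.

\paragraph{Equations:} For some $m\le\poly n$ there is a system of equations
\[v_{j_1}v_{j_2}+v_{j_3}=1\qquad(n<j\le m)\]
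in variables $v_0,\ldots,v_m$ with two properties. First, over any field, every solution with $v_0=1$ has $(v_1,\ldots,v_n)$ equal to a valid input of $f$. Second, every valid input extends to a $0/1$ solution with $v_0=1$. To get the system, write the circuit with NAND gates and output wire $v_0$, and include one equation per gate. For each $i\in[n]$, add a variable $v_i'$ and the equations $v_iv_0+v_i'=1$ and $v_iv_i+v_i'=1$, which force $v_i\in\{0,1\}$. Then pad with unused variables.

\paragraph{Parameters:} Let $\Delta=17n$, $e=2(m\Delta)^2$, and $b=\lceil\log n\rceil$. Let $p\in[e^2,2e^2]$ be prime, let $q=p^2$, and fix $\iota\in\F_q\setminus\F_p$. Fix $\theta$ of degree $\Delta$ over $\F_p$. Let $\theta_i=i$ for $0\le i\le n$, and let $\theta_j=\theta+j$ for $n<j\le m$. The latter elements generate $\F_{p^\Delta}$ and have distinct traces, so their minimal polynomials are distinct and have degree $\Delta$. Let $Z\in\F_p[T]$ be the product of these minimal polynomials. By the Chinese remainder theorem, there are $\lambda_1,\lambda_2,\lambda_3\in\F_p[T]$ of degree less than $m\Delta$ with $\lambda_\ell(\theta_j)=\theta_{j_\ell}$ for all $n<j\le m$.

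\paragraph{Legal polynomials:} Write $C\in\F_q[T]$ as $c+\iota h$ with $c,h\in\F_p[T]$. Call $C$ \emph{legal} if
\begin{equation} \label{eq:legal}
c(0)=1\qquad\text{and}\qquad c(\lambda_1)\,c(\lambda_2)+c(\lambda_3)-1~=~Zh.
\end{equation}
Substituting $T=\theta_j$ shows that $v_i=c(\theta_i)$ then solves the system. So for legal $C$, the string $z(C)=(c(1),\ldots,c(n))$ is a valid input of $f$.

Let $V_j$ be the space of polynomials over $\F_q$ of degree at most $j$, and let $S=V_e^b\times V_e^b$. Define $g\colon S\to V_{2e}$ and the total function $F\colon S\to\{0,1\}$ by
\[g(x,y)=\sum_{i=1}^bx_iy_i\qquad\qquad F(x,y)=1~\Leftrightarrow~\text{$C=g(x,y)$ is legal and $f(z(C))=1$}.\]
We call $F$ the \emph{totalization} of $f$. Encoding field elements by any surjection from $\lceil\log q\rceil$-bit strings gives input length $N=n^{\Theta(1)}$.

\begin{lemma} \label{lem:upper}
With $O(\log^2N)$ communication, Alice and Bob can compute $c(\tau)$ and $h(\tau)$ for any given $\tau\in\F_p$. With the same bound, they can run a randomized test that always accepts legal $C$ and rejects illegal $C$ with probability at least $2/3$.
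\end{lemma}

\begin{proof}
They exchange all $x_i(\tau)$ and $y_i(\tau)$. For the test, they check $c(0)=1$ and evaluate the identity in \eqref{eq:legal} at a random point of $\F_p$. Both sides have degree at most $4em\Delta\le p/3$.
\end{proof}

\paragraph{Measures:} For each valid $z$, fix a $0/1$ solution $v$ that extends $z$ and has $v_0=1$. Sample $c\in\F_p[T]$ uniformly among polynomials of degree less than $m\Delta$ with $c(\theta_i)=v_i$ for all $0\le i\le m$. The left side of the identity in \eqref{eq:legal} is divisible by $Z$, and we let $h$ be the quotient. Let $\pi_z$ be the distribution of $C=c+\iota h$. Every such $C$ is legal, has $z(C)=z$, and has degree at most $e$.

For $A\subseteq S$, let $u(A)=|A|/|S|$. For $C\in V_{2e}$ and for a distribution $\beta$ over valid inputs of $f$, define
\[\mu_C(A)=q^{2e+1}\,u\bigl(A\cap g^{-1}(C)\bigr)\qquad\qquad\mu_\beta(A)=\Ex_{z\sim\beta}\,\Ex_{C\sim\pi_z}\bigl[\mu_C(A)\bigr].\]
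For a measure $\nu$ and a function $\varphi$, we write $\nu(\varphi)$ for the integral.


\subsection{The lifting lemma} \label{sec:lifting}

Identify $V_j$ with the homogeneous polynomials (forms) of degree $j$ in two variables. A \emph{modulus} is a nonzero form $D$, and $|D|$ is its degree. Two elements of $V_j$ are congruent modulo $D$ if their difference is a multiple of $D$ as a form. There are $q^{\min(|D|,\,j+1)}$ classes. Working with forms lets us treat leading coefficients as residues. Congruence of vectors is coordinatewise.

The next definition adapts blockwise density \cite{GLM16,GPW20}. For $|D|\le e+1$, a nonempty rectangle $X\times Y\subseteq S$ is \emph{$(D,\kappa)$-dense} if:
\begin{itemize}
\item[(i)] $x\bmod D$, $y\bmod D$, and $g(x,y)\bmod D^2$ are constant on $X\times Y$.
\item[(ii)] For every modulus $E$ with $|DE|\le e+1$, every class modulo $DE$ contains at most a $q^{-(b-\kappa)|E|}$ fraction of $X$, and likewise for $Y$.
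\end{itemize}
We say $C$ \emph{matches} the rectangle if $C$ is congruent modulo $D^2$ to the values of $g$ on it.

\begin{lemma} \label{lem:balance}
If $R$ is $(D,\kappa)$-dense with $|D|\le e$ and $\kappa\le b/2-5$, then $\mu_C(R)=(1\pm0.01)\,q^{2|D|}u(R)$ for every $C\in V_{2e}$ that matches $R$.
\end{lemma}

Of course $\mu_C(R)=0$ if $C$ does not match $R$. When $|D|=e+1$, the upper bound in Lemma~\ref{lem:balance} holds trivially.

\begin{lemma} \label{lem:hide}
There are sets $J(D)\subseteq[n]$ with $|J(D)|\le4|D|$ and $J(DE)=J(D)\cup J(E)$, such that for $|D|\le n$, the distribution of $C\bmod D^2$ under $\pi_z$ depends only on the bits of $z$ in $J(D)$.
\end{lemma}

For $\kappa\le b/2-5$, a \emph{$\kappa$-cell} $\Gamma$ consists of a modulus $D$ with $|D|\le n$, a $(D,\kappa)$-dense rectangle $R$, and an assignment $\rho\in\{0,1\}^{J(D)}$, such that the \emph{weight}
\[\wt(\Gamma)~=~q^{2|D|}\,u(R)\cdot\Pr_{C\sim\pi_z}[\text{$C$ matches $R$}]\]
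is positive for some valid $z$ agreeing with $\rho$. By Lemma~\ref{lem:hide}, all such $z$ give the same weight. The \emph{degree} of $\Gamma$ is $|D|$. A distribution $\beta$ \emph{fits} $\Gamma$ if it is supported on valid inputs that agree with $\rho$. In that case we define the measure
\[\beta_\Gamma(A)~=~\mu_\beta(A\cap R)/\wt(\Gamma).\]
It is linear in $\beta$, and Lemma~\ref{lem:balance} gives
\begin{equation} \label{eq:mass}
\beta_\Gamma(S)=1\pm0.01\qquad\text{for every $\beta$ that fits $\Gamma$.}
\end{equation}
The whole space $S$, with $D=1$, is a $0$-cell of weight $1$.

For a partial assignment $\sigma$, let $|\sigma|$ be the number of assigned bits, let $\beta(\sigma)$ be the probability of agreeing with $\sigma$, and let $\beta|\sigma$ be the conditional distribution.

\begin{lemma}[Lifting] \label{lem:lift}
Let $\Gamma$ be a $\kappa$-cell with rectangle $R$, where $2\kappa+9\le b/2-5$, and let $\beta$ fit $\Gamma$. Let $s\ge1$ be an integer with $\deg\Gamma+s\le n$. Suppose a rectangle $Q$ and a function $\varphi\colon S\to(-\infty,1]$ satisfy $\beta_\Gamma(\varphi\one_Q)\ge2^{-s}$. Then there is a $(2\kappa+9)$-cell $\Gamma'$ of degree at most $\deg\Gamma+s$, whose rectangle is contained in $Q\cap R$ and whose assignment extends that of $\Gamma$ by some $\sigma$, such that
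\[|\sigma|\le4s\qquad\qquad\beta(\sigma)\wt(\Gamma')\ge q^{-3bs}\wt(\Gamma)\qquad\qquad(\beta|\sigma)_{\Gamma'}(\varphi)>0.\]
\end{lemma}

The losses in Lemma~\ref{lem:lift} depend only on the mass of $Q$ relative to $\Gamma$, and not on how small $\Gamma$ is. This is what allows us to nest the boosting steps.


\section{Proof of the lifting lemma} \label{sec:proof}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Let $e'=e-|D|$. Fix $(x^0,y^0)\in R$, and write any $(x,y)\in R$ as $x=x^0+Dx'$ and $y=y^0+Dy'$ with $x',y'\in V_{e'}^b$. By (i), $g(x,y^0)-g(x^0,y^0)=D^2a(x)$ and $g(x^0,y)-g(x^0,y^0)=D^2a'(y)$ for some $a(x),a'(y)\in V_{2e'}$. Thus
\[g(x,y)~=~g(x^0,y^0)+D^2\bigl(a(x)+a'(y)+g(x',y')\bigr).\]
It suffices to show that for uniform $(x,y)\in R$, the term in parentheses takes each value in $V_{2e'}$ with probability $(1\pm0.01)q^{-(2e'+1)}$. Fix a nontrivial additive character $\chi$ of $\F_q$. By Fourier inversion, it suffices that the biases
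\[B(\omega)~=~\Bigl|\Ex\bigl[\chi\bigl(\omega(a(x)+a'(y)+g(x',y'))\bigr)\bigr]\Bigr|\]
sum to at most $0.01$ over all nonzero linear functionals $\omega$ on $V_{2e'}$.

We use a classical fact of Sylvester about such functionals. Let $E$ be a modulus of least degree such that $\omega$ vanishes on all multiples of $E$. Then $1\le|E|\le e'+1$, since in degree $e'+1$ this imposes $e'$ linear conditions on a space of dimension $e'+2$. The fact is that the bilinear form $(P,P')\mapsto\omega(PP')$ on $V_{e'}$ induces a nondegenerate form on the classes modulo $E$. To see this, suppose $\omega$ vanishes on all multiples of a nonzero $P\in V_{e'}$, and let $A=\gcd(E,P)$. The coprime forms $E/A$ and $P/A$ generate all forms of degree at least $|E|+e'-2|A|-1$, which includes degree $2e'-|A|$. So $\omega$ vanishes on all multiples of $A$, and minimality forces $E$ to divide $P$.

Therefore $\chi(\omega(g(x',y')))$ depends only on $x'$ and $y'$ modulo $E$. As a matrix indexed by these classes, it has orthogonal rows and operator norm $q^{b|E|/2}$. By (ii), the distributions of $x'\bmod E$ and $y'\bmod E$ each have Euclidean norm at most $q^{-(b-\kappa)|E|/2}$. Including the phases $\chi(\omega(a(x)))$ and $\chi(\omega(a'(y)))$ cannot increase these norms. So $B(\omega)\le q^{(\kappa-b/2)|E|}\le q^{-5|E|}$. At most $q^{j+1}\cdot q^j\le q^{3j}$ functionals have $|E|=j$, so the biases sum to at most $\sum_{j\ge1}q^{-2j}\le0.01$.
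\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Let $D_0\in\F_q[T]$ be the polynomial corresponding to $D$, and let $\lambda_0=T$. Let $J(D)$ be the set of $i\in[n]$ such that $i=\lambda_\ell(\xi)$ for some $0\le\ell\le3$ and some root $\xi$ of $D_0$ in the algebraic closure. The size bound and the product rule are immediate.

Assume $|D|\le n$. Let $\overline{D_0}$ be the conjugate of $D_0$ over $\F_p$, and let $W=(D_0\overline{D_0})^2\in\F_p[T]$, which has degree at most $4n$. Let $M$ be the product, over $0\le\ell\le3$, of the characteristic polynomials of multiplication by $\lambda_\ell$ on $\F_p[T]/(W)$. Then $\deg M\le16n<\Delta$, so both $M$ and $W$ are coprime to $Z$. The roots of $M$ are the values of the $\lambda_\ell$ at roots of $W$. Those that lie in $[n]$ are exactly $J(D)$, because every root of $W$ is conjugate over $\F_p$ to a root of $D_0$.

The constraints on $c$ prescribe its residue modulo $Z\cdot\prod_{i=0}^n(T-i)$. The product of this polynomial with $M$ has degree at most $(m-n)\Delta+n+1+16n\le m\Delta$. By the Chinese remainder theorem, $c\bmod M$ is therefore uniform subject to $c(i)=v_i$ for the roots $i\in\{0,\ldots,n\}$ of $M$. Since $v_0=1$, this distribution depends only on the bits of $z$ in $J(D)$.

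It remains to see that $c\bmod M$ determines $C\bmod D^2$, by a rule that does not involve $z$. By the Cayley--Hamilton theorem, $W$ divides $M(\lambda_\ell)$. So $c\bmod M$ determines $c(\lambda_\ell)\bmod W$ for $0\le\ell\le3$. Since $Z$ is invertible modulo $W$, \eqref{eq:legal} then determines $h\bmod W$, and hence $C$ modulo the polynomial $D_0^2$. Finally, if two polynomials of degree at most $e$ differ by a multiple of $D_0^2$, then the quotient has degree at most $e\le2e-2|D|$, so they are congruent modulo $D^2$ in $V_{2e}$.
\end{proof}

Next we give a density-restoring partition in the spirit of \cite{GLM16,GPW20}.

\begin{lemma} \label{lem:partition}
Let $R$ be $(D,\kappa)$-dense and let $\kappa'=2\kappa+9\le b$. Every subrectangle of $R$ can be partitioned into rectangles, each $(DE,\kappa')$-dense for some modulus $E$, such that for every $w\ge0$, at most $q^{(2b-\kappa'+6)w}$ of them have $|E|=w$.
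\end{lemma}

\begin{proof}
We describe a recursive procedure that takes a rectangle $X\times Y$ and a modulus $D'$ for which (i) holds. The first call is on the given subrectangle and $D$.

While the rectangle is nonempty and violates (ii) for $(D',\kappa')$, do the following. Say the violation is in $X$; the other case is symmetric. Then for some $E$, necessarily with $|E|\ge1$, the set $X^*$ of rows in some class modulo $D'E$ is more than a $q^{-(b-\kappa')|E|}$ fraction of $X$. Remove $X^*$ from $X$. Cut $X^*\times Y$ into at most $q^{b|E|}$ rectangles according to $y\bmod D'E$. In each of them, pick a point $(x^0,y^0)$ and cut again, according to the values of $g(x,y^0)$ and $g(x^0,y)$ modulo $(D'E)^2$. Each of these two quantities takes at most $q^{2|E|}$ values, since $g$ is already constant modulo $D'^2$. On each resulting rectangle,
\[g(x,y)~\equiv~g(x,y^0)+g(x^0,y)-g(x^0,y^0)\pmod{(D'E)^2}\]
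is constant, so (i) holds for $D'E$. Recurse on each of them with the modulus $D'E$. When the loop ends, output what remains of $X\times Y$, if it is nonempty.

The procedure terminates, and each call outputs at most one piece, which is dense for that call's modulus. Within one call, each removal from $X$ with $|E|=j$ deletes more than a $q^{-(b-\kappa')j}$ fraction of the remaining rows. Since $\ln|V_e^b|+1\le q/2$, there are at most $(q/2)\,q^{(b-\kappa')j}$ such removals, and likewise for $Y$. So one call makes at most
\[q^{1+(b-\kappa')j}\cdot q^{(b+4)j}~\le~q^{(2b-\kappa'+5)j}\]
recursive calls that raise the degree by $j$. There are at most $2^w\le q^w$ ways to write $w$ as an ordered sum of positive integers, so at most $q^{(2b-\kappa'+6)w}$ calls have a modulus of degree $|D|+w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let $D$ be the modulus of $\Gamma$, and apply Lemma~\ref{lem:partition} to $Q\cap R$. Consider a piece $R'$ with modulus $DE$ and $|E|=w$. Its rows lie in one class modulo $DE$, and so do its columns. Hence $u(R')\le q^{-2(b-\kappa)w}u(R)$ by the density of $R$. Any $C$ that matches $R'$ also matches $R$, so Lemma~\ref{lem:balance} gives
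\[\beta_\Gamma(R')~\le~1.01\,q^{2w}\,u(R')/u(R)~\le~1.01\,q^{(2-2b+2\kappa)w}.\]
There are at most $q^{(2b-2\kappa-3)w}$ such pieces, so their total mass is at most $1.01q^{-w}$. The pieces with $w>s$ thus have total mass at most $2^{-s-1}$. Since $\varphi\le1$, the pieces with $w\le s$ contribute at least $2^{-s-1}$ to $\beta_\Gamma(\varphi\one_Q)$.

There are at most $2q^{2bs}$ of the latter pieces. Split the contribution of each according to the restriction $\sigma$ of $z$ to $J(DE)\setminus J(D)$, a set of size at most $4s$. For some $R'$ and $\sigma$,
\[\beta(\sigma)\cdot\mu_{\beta|\sigma}(\varphi\one_{R'})~\ge~\frac{2^{-s-1}}{2q^{2bs}\cdot16^s}\,\wt(\Gamma)~\ge~1.01\,q^{-3bs}\wt(\Gamma).\]
Let $\Gamma'$ consist of $DE$, $R'$, and the assignment of $\Gamma$ extended by $\sigma$. By Lemmas~\ref{lem:balance} and~\ref{lem:hide}, we have $\mu_{\beta|\sigma}(\varphi\one_{R'})\le\mu_{\beta|\sigma}(R')\le1.01\wt(\Gamma')$. So $\Gamma'$ is a cell with all the stated properties.
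\end{proof}


\section{Going back and forth} \label{sec:transfer}

We now state the property of the outer function that drives the lower bound. It makes no reference to communication. Let $\alpha$ and $\beta$ be distributions over $\{0,1\}^n$. Every ordered pair $(\alpha,\beta)$ is a \emph{$0$-pair of width $w$}. For $k\ge1$, we say $(\alpha,\beta)$ is a \emph{$k$-pair of width $w$} if for every partial assignment $\sigma$ with $|\sigma|\le w$ and $\beta(\sigma)>0$, there is a distribution $\alpha'$, called a \emph{response} to $\sigma$, such that:
\begin{itemize}
\item $\alpha'$ is supported on strings that agree with $\sigma$.
\item $\alpha\ge4^{-|\sigma|}\beta(\sigma)\cdot\alpha'$ pointwise.
\item $\alpha'$ is a mixture of distributions $\alpha''$ for which $(\beta|\sigma,\,\alpha'')$ is a $(k-1)$-pair of width $w$.
\end{itemize}
Note that the two sides trade places in the last condition.

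Given $d\ge2$, define
\[\Lambda=\lceil3b\log q\rceil+8\qquad\qquad t_k=(d^3\Lambda^2)^k\qquad\qquad s_k=2d\,t_k.\]
The next lemma covers partial functions $G$, because it will be applied to the entries of checklists.

\begin{lemma} \label{lem:transfer}
Let $k\ge1$, and let $G\colon S\to\{0,1,\bot\}$ have a $k$-level protocol of cost $d$. Let $\Gamma$ be a $\kappa$-cell with $2^k(\kappa+9)\le b/2$ and $\deg\Gamma+t_{k+1}\le n$. Let $(\alpha,\beta)$ be a $k$-pair of width $t_{k+1}$, where both distributions fit $\Gamma$. Then:
\[\beta_\Gamma(G=1)~\ge~2^{t_k}\beta_\Gamma(G=\bot)+2^{-s_k}\qquad\Rightarrow\qquad\alpha_\Gamma(G\ne0)~\ge~2^{-t_{k+1}/2}\]
\end{lemma}

\begin{proof}
We use induction on $k$. In both the base case and the inductive step, we apply Lemma~\ref{lem:lift} with some $s=O(d^3t_k)$, where the hidden constant is absolute. Since $\Lambda\ge\log n$ and $n$ is large,
\[\Lambda s+s_{k-1}\le t_{k+1}/2\qquad\text{and}\qquad4s+t_k\le t_{k+1}.\]
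So Lemma~\ref{lem:lift} is applicable and yields some $\Gamma'$ and $\sigma$, and there is a response $\alpha'$ to $\sigma$. The distribution $\alpha'$ fits $\Gamma'$, because it agrees with $\sigma$ and its support is contained in that of $\alpha$. We will show
\begin{equation} \label{eq:goal}
\alpha'_{\Gamma'}(G\ne0)~\ge~2^{-s_{k-1}}.
\end{equation}
This suffices, since then
\[\alpha_\Gamma(G\ne0)~\ge~4^{-4s}\,\beta(\sigma)\,\frac{\wt(\Gamma')}{\wt(\Gamma)}\cdot\alpha'_{\Gamma'}(G\ne0)~\ge~2^{-\Lambda s-s_{k-1}}~\ge~2^{-t_{k+1}/2}.\]

\paragraph{Base case:} If $k=1$, some rectangle $Q$ of the protocol has $\beta_\Gamma(Q)\ge2^{-s_1-d}$. Apply Lemma~\ref{lem:lift} with $\varphi=1$ and $s=s_1+d$. The rectangle of $\Gamma'$ lies in $Q$ and so contains no $0$-input of $G$. Thus \eqref{eq:goal} follows from \eqref{eq:mass}.

\paragraph{Boosting under $\beta$:} Let $k\ge2$ and $t=t_k-d$. For some checklist $(G_1,\ldots,G_d)$, the set $A$ of valid inputs of $G$ that pass it satisfies
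\[\beta_\Gamma(A)~\ge~2^{-d}\beta_\Gamma(G=1)~\ge~2^t\beta_\Gamma(G=\bot)+2^{-s_k-d}.\]
Let $\delta=2^{-s_k-t_k-2}$. Consider the protocol that runs a randomized protocol with error $\delta/d$ for each $G_i$ and accepts if they all output $0$. It has cost $O(d^2s_k)$. It decides membership in $A$ with error at most $\delta$ on the valid inputs of $G$, because each valid input outside $A$ has $G_i=1$ for some $i$.

Let $\varphi$ be $1$ on $A$ and $1-2^t$ elsewhere. Averaging over the coins,
\[\Ex\bigl[\beta_\Gamma(\varphi\one_{\text{accept}})\bigr]~\ge~\beta_\Gamma(A)-2^t\beta_\Gamma(G=\bot)-1.01\cdot2^t\delta~\ge~2^{-s_k-d-1}.\]
So for some outcome of the coins, some accepting rectangle $Q$ has $\beta_\Gamma(\varphi\one_Q)\ge2^{-s}$, where $s=O(d^2s_k)=O(d^3t_k)$. Apply Lemma~\ref{lem:lift}, and let $\beta'=\beta|\sigma$. From $\beta'_{\Gamma'}(\varphi)>0$ and \eqref{eq:mass} we get $\beta'_{\Gamma'}(S\setminus A)<1.01\cdot2^{-t}$. In particular,
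\begin{equation} \label{eq:boosted}
\beta'_{\Gamma'}(G_i\ne0)~<~2^{-t_k/2}\qquad\text{for all $i$.}
\end{equation}

\paragraph{Switching to $\alpha$:} Consider any component $\alpha''$ of the mixture $\alpha'$. The induction hypothesis applies to $G_i$, the cell $\Gamma'$, and the $(k-1)$-pair $(\beta',\alpha'')$. Indeed, both distributions fit $\Gamma'$, the quantity $\kappa+9$ has doubled, and $\deg\Gamma'+t_k\le\deg\Gamma+s+t_k\le n$. By \eqref{eq:boosted}, the conclusion of the implication fails, so its premise fails too. Averaging over the components gives
\begin{equation} \label{eq:step}
\alpha'_{\Gamma'}(G_i=1)~\le~2^{t_{k-1}}\alpha'_{\Gamma'}(G_i=\bot)+2^{-s_{k-1}}\qquad\text{for all $i$.}
\end{equation}

For $0\le i\le d$, let $B_i$ be the set of inputs where $G=\bot$ or $G_j\ne0$ for some $j\le i$, and let $\varepsilon_i=\alpha'_{\Gamma'}(B_i)$. If $\varepsilon_0\ge2^{-s_{k-1}}$, then \eqref{eq:goal} already holds, so assume otherwise. By the first requirement on checklists, $G_i\ne\bot$ outside $B_{i-1}$. Hence \eqref{eq:step} gives
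\[\varepsilon_i~\le~\varepsilon_{i-1}+\alpha'_{\Gamma'}(G_i=1)~\le~(1+2^{t_{k-1}})\,\varepsilon_{i-1}+2^{-s_{k-1}}.\]
It follows that $\varepsilon_d\le(2+2^{t_{k-1}})^d\cdot2^{-2d\,t_{k-1}}\le1/2$. Every input outside $B_d$ is valid and passes the checklist, so it is a $1$-input of $G$. By \eqref{eq:mass}, $\alpha'_{\Gamma'}(G=1)\ge0.49$, which proves \eqref{eq:goal}.
\end{proof}

\begin{corollary} \label{cor:lower}
Let $k\ge1$ be a constant. Suppose $(\alpha,\beta)$ is a $k$-pair of width $w\le n$, where $\alpha$ is supported on $f^{-1}(0)$ and $\beta$ on $f^{-1}(1)$. Then every $k$-level protocol for the totalization $F$ has cost $\Omega\bigl(w^{1/(3k+3)}/\log^{4/3}n\bigr)$.
\end{corollary}

\begin{proof}
Let $d$ be the cost, and suppose $t_{k+1}\le w$. Let $\Gamma$ be the whole space. Since $b=\lceil\log n\rceil$, Lemma~\ref{lem:transfer} applies to $G=F$ for large $n$. We have $\beta_\Gamma(F=1)\ge0.99$ and $\beta_\Gamma(F=\bot)=0$, but $\alpha_\Gamma(F\ne0)=0$, a contradiction. So $(d^3\Lambda^2)^{k+1}>w$, and $\Lambda=O(\log^2n)$.
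\end{proof}


\section{\texorpdfstring{$\BPP\not\subseteq\NP^{\RP_k}$}{BPP is outside the hierarchy}} \label{sec:bpp}

For Theorem~\ref{thm:bpp}, let $n$ be a multiple of $3$, and let $F$ be the totalization of
\[f(z)~=~\begin{cases}1&\text{if $z$ has exactly $2n/3$ ones}\\0&\text{if $z$ has exactly $n/3$ ones}\\\bot&\text{otherwise.}\end{cases}\]

$F\in\BPP$: Using Lemma~\ref{lem:upper}, run the legality test, and read $c(i)$ for one uniformly random $i\in[n]$. Accept iff the test accepts and $c(i)=1$. The error is at most $1/3$ whether or not $C$ is legal, and the cost is $O(\log^2N)$.

$F\notin\NP^{\RP_{k-1}}$ for any $k\ge1$: Let $\alpha$ and $\beta$ be uniform over $f^{-1}(0)$ and $f^{-1}(1)$, and let $w=\lfloor n/(12k)\rfloor$. Under either distribution, after conditioning on at most $n/12$ bits, each remaining bit takes each value with probability at least $(n/3-n/12)/n=1/4$.

We claim that for $0\le j\le k$ and every partial assignment $\tau$ with $|\tau|\le(k-j)w$, both $(\alpha|\tau,\,\beta|\tau)$ and $(\beta|\tau,\,\alpha|\tau)$ are $j$-pairs of width $w$. This is trivial for $j=0$. For $j\ge1$, consider the first pair; the second is symmetric. Given $\sigma$ compatible with $\tau$ and with $|\sigma|\le w$, respond with $\alpha'=\alpha|(\tau\cup\sigma)$. Since $(\alpha|\tau)(\sigma)\ge4^{-|\sigma|}$, we have $\alpha|\tau\ge4^{-|\sigma|}\alpha'$. By induction, $(\beta|(\tau\cup\sigma),\,\alpha')$ is a $(j-1)$-pair. This proves the claim.

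So $(\alpha,\beta)$ is a $k$-pair of width $w$. By Corollary~\ref{cor:lower} and Lemma~\ref{lem:normal}, every $\NP^G$-type protocol for $F$ with $G\in\RP_{k-1}$ has cost $N^{\Omega(1/k)}$. The function $F$ does not depend on $k$, so Theorem~\ref{thm:bpp} follows.

The query complexity separation asked for in \cite{Wat26} is a consequence. An efficient $\NP^{\RP_k}$-type decision tree for $f$ would give an efficient protocol for $F$, which makes one $\RP$ query to check legality and reads bits of $z(C)$ by Lemma~\ref{lem:upper}.


\section{\texorpdfstring{$\coRP_k\not\subseteq\NP^{\RP_{k-1}}$}{The hierarchy is infinite}} \label{sec:strict}

For Theorem~\ref{thm:strict}, let $r$ be a multiple of $4$ and $n=r^k$. Let $f_0$ be the identity on one bit, and define $f_j$ on $r$ blocks of length $r^{j-1}$ by
\[f_j(z^1,\ldots,z^r)~=~\begin{cases}1&\text{if $f_{j-1}$ is $0$ on all blocks}\\0&\text{if $f_{j-1}$ is $1$ on half of the blocks and $0$ on the other half}\\\bot&\text{otherwise.}\end{cases}\]
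Let $F$ be the totalization of $f_k$. We view the $n$ coordinates as the leaves of an $r$-ary tree of height $k$, and we write $z_\nu$ for the part of $z$ below a node $\nu$.

$F\in\coRP_k$: For a node $\nu$ of height $j\ge1$, define the total function $H_\nu$ to be $1$ iff $C$ is illegal or $f_j(z(C)_\nu)=0$. At the root, $H_\nu$ is the complement of $F$. We show $H_\nu\in\RP_j$ by induction.

For $j=1$, run the legality test and read $c(i)$ at two independent random children $i$ of $\nu$. Accept iff the test rejects or one of the two values is $1$. For $j\ge2$, first ask an $\RP$ oracle whether $C$ is illegal, and accept if it is. Otherwise, query $H_{\nu'}$ for two independent random children $\nu'$, and accept iff one of the answers is $0$. In both cases, $0$-inputs are never accepted and $1$-inputs are accepted with probability at least $2/3$. All the oracles are total, and they can be merged into one by including the oracle's name in the query.

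$F\notin\NP^{\RP_{k-1}}$: Let $\alpha_j$ and $\beta_j$ be uniform over $f_j^{-1}(0)$ and $f_j^{-1}(1)$. To sample from $\beta_j$, fill every child independently from $\alpha_{j-1}$. To sample from $\alpha_j$, \emph{mark} a uniformly random half of the children, then fill the marked ones from $\beta_{j-1}$ and the others from $\alpha_{j-1}$.

We claim that for every set $\mathcal U$ of nodes of height $j$, and every distribution $\gamma$ on the leaves not below $\mathcal U$, the distributions
\[\alpha=\gamma\times\alpha_j^{\mathcal U}\qquad\text{and}\qquad\beta=\gamma\times\beta_j^{\mathcal U}\]
form a $j$-pair $(\alpha,\beta)$ of width $r/4$. This is trivial for $j=0$. Let $j\ge1$, and let $\sigma$ satisfy $|\sigma|\le r/4$ and $\beta(\sigma)>0$. Call a child of a node in $\mathcal U$ \emph{touched} if $\sigma$ assigns a leaf in its subtree. Let $\alpha^*$ be $\alpha$ conditioned on no touched child being marked. This event has probability at least $4^{-|\sigma|}$, because $(r/2-i)/(r-i)\ge1/4$ for $0\le i<r/4$.

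Under $\alpha^*$, whatever the marks are, the leaves assigned by $\sigma$ have the same joint distribution as under $\beta$. So $\alpha^*(\sigma)=\beta(\sigma)$, and $\alpha'=\alpha^*|\sigma$ satisfies $\alpha\ge4^{-|\sigma|}\beta(\sigma)\alpha'$. Now split $\alpha'$ into components according to the set $\mathcal M$ of all marked children. Let $\gamma_{\mathcal M}$ be the marginal of $\beta|\sigma$ on the leaves not below $\mathcal M$. Since no node of $\mathcal M$ is touched, the component $\alpha''$ for $\mathcal M$ satisfies
\[\beta|\sigma=\gamma_{\mathcal M}\times\alpha_{j-1}^{\mathcal M}\qquad\text{and}\qquad\alpha''=\gamma_{\mathcal M}\times\beta_{j-1}^{\mathcal M}.\]
By induction, $(\beta|\sigma,\,\alpha'')$ is a $(j-1)$-pair of width $r/4$. So $\alpha'$ is a response to $\sigma$, which proves the claim.

Taking $\mathcal U$ to consist of the root shows that $(\alpha_k,\beta_k)$ is a $k$-pair of width $n^{1/k}/4$. By Corollary~\ref{cor:lower} and Lemma~\ref{lem:normal}, every $\NP^G$-type protocol for $F$ with $G\in\RP_{k-1}$ has cost $N^{\Omega(1/k^2)}$. This proves Theorem~\ref{thm:strict}.


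\section*{AI usage statement}

The results and text of this paper were produced by an AI system.

\small
\begin{thebibliography}{BCGV16}

\bibitem[ABB+16]{ABB16} A.~Anshu, A.~Belovs, S.~Ben-David, M.~G\"o\"os, R.~Jain, R.~Kothari, T.~Lee, and M.~Santha. Separations in communication complexity using cheat sheets and information complexity. In \emph{FOCS}, 2016.

\bibitem[ABK16]{ABK16} S.~Aaronson, S.~Ben-David, and R.~Kothari. Separations in query complexity using cheat sheets. In \emph{STOC}, 2016.

\bibitem[AK00]{AK00} C.~Ash and J.~Knight. \emph{Computable Structures and the Hyperarithmetical Hierarchy}. Elsevier, 2000.

\bibitem[AW09]{AW09} S.~Aaronson and A.~Wigderson. Algebrization: A new barrier in complexity theory. \emph{ACM Transactions on Computation Theory}, 1(1), 2009.

\bibitem[BBC+19]{BBC19} D.~Boneh, E.~Boyle, H.~Corrigan-Gibbs, N.~Gilboa, and Y.~Ishai. Zero-knowledge proofs on secret-shared data via fully linear PCPs. In \emph{CRYPTO}, 2019.

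\bibitem[BCGV16]{BCGV16} E.~Ben-Sasson, A.~Chiesa, A.~Gabizon, and M.~Virza. Quasi-linear size zero knowledge from linear-algebraic PCPs. In \emph{TCC}, 2016.

\bibitem[BF99]{BF99} H.~Buhrman and L.~Fortnow. One-sided versus two-sided error in probabilistic computation. In \emph{STACS}, 1999.

\bibitem[Gav25]{Gav25} D.~Gavinsky. Unambiguous parity-query complexity. \emph{Random Structures and Algorithms}, 66(3), 2025.

\bibitem[Gav26]{Gav26} D.~Gavinsky. On the quantum communication complexity of total functions. arXiv:2608.18784, 2026.

\bibitem[GGPR13]{GGPR13} R.~Gennaro, C.~Gentry, B.~Parno, and M.~Raykova. Quadratic span programs and succinct NIZKs without PCPs. In \emph{EUROCRYPT}, 2013.

\bibitem[GHR+26]{GHR26} M.~G\"o\"os, N.~Harms, A.~Riazanov, A.~Sofronova, D.~Sokolov, and W.~Yuan. Pseudodeterministic communication complexity. In \emph{STOC}, 2026.

\bibitem[GLM+16]{GLM16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM Journal on Computing}, 45(5), 2016.

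\bibitem[GPW20]{GPW20} M.~G\"o\"os, T.~Pitassi, and T.~Watson. Query-to-communication lifting for BPP. \emph{SIAM Journal on Computing}, 49(4), 2020.

\bibitem[HH24]{HH24} H.~Hatami and P.~Hatami. Structure in communication complexity and constant-cost complexity classes. arXiv:2401.14623, 2024.

\bibitem[Kla03]{Kla03} H.~Klauck. Rectangle size bounds and threshold covers in communication complexity. In \emph{CCC}, 2003.

\bibitem[KPT97]{KPT97} J.~Kilian, E.~Petrank, and G.~Tardos. Probabilistically checkable proofs with zero knowledge. In \emph{STOC}, 1997.

\bibitem[Lau83]{Lau83} C.~Lautemann. BPP and the polynomial hierarchy. \emph{Information Processing Letters}, 17(4), 1983.

\bibitem[MV96]{MV96} A.~Muchnik and N.~Vereshchagin. A general method to construct oracles realizing given relationships between complexity classes. \emph{Theoretical Computer Science}, 157(2), 1996.

\bibitem[PSS14]{PSS14} P.~Papakonstantinou, D.~Scheder, and H.~Song. Overlays and limited memory communication. In \emph{CCC}, 2014.

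\bibitem[PSS23]{PSS23} T.~Pitassi, M.~Shirley, and A.~Shraibman. The strength of equality oracles in communication. In \emph{ITCS}, 2023.

\bibitem[PSW21]{PSW21} T.~Pitassi, M.~Shirley, and T.~Watson. Nondeterministic and randomized boolean hierarchies in communication complexity. \emph{Computational Complexity}, 30(2), 2021.

\bibitem[Wat26]{Wat26} T.~Watson. Pseudodeterminism and $\MA\ne\NP^{\BPP}$ in communication complexity. arXiv:2608.26425, 2026.

\bibitem[WW26]{WW26} H.~Wang and P.~Wu. Efficient randomized communication without large monochromatic rectangles. arXiv:2609.20763, 2026.

\end{thebibliography}

\end{document}
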